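\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\Area}{\operatorname{Area}}
\def\si{\sigma}
\def\eps{\epsilon}

\begin{document}

\title[No coarse Baumslag--Solitar subgroups]{Non-hyperbolic groups with no coarse Baumslag--Solitar subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct non-hyperbolic groups with finite aspherical presentations into which no Baumslag--Solitar group, not even $\Z^2$, coarsely embeds. Thus the Gromov--Gersten question has a negative answer also when subgroups are replaced by coarsely embedded copies. We further show that adding finitely many groups to the list of obstructions does not change the answer.
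\end{abstract}

\maketitle

\section{Introduction}
By the Flat Plane Theorem, see \cite[III.H.1.5]{BH}, a group that acts properly and cocompactly on a CAT(0) space either is hyperbolic or contains a quasi-isometrically embedded Euclidean plane. Beyond non-positive curvature, the standard obstructions to hyperbolicity are the Baumslag--Solitar groups
$$\BS(m,n)=\langle a,b\mid ba^mb^{-1}=a^n\rangle,\qquad m,n\neq0,$$
among which is $\BS(1,1)=\Z^2$. A well-known question, attributed to Gromov and to Gersten, asked whether a group with a finite classifying space and no Baumslag--Solitar subgroup must be hyperbolic \cite[Q 1.1]{Bestvina}.

A positive answer for one-relator groups has recently been announced \cite{OpenAI}. In general the answer is negative. Brady \cite{Brady} found a finitely presented non-hyperbolic subgroup of a hyperbolic group, and Italiano, Martelli, and Migliorini \cite{IMM} found one with a finite classifying space.

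These results do not decide the geometric content of the question. The absence of a subgroup $\Z^2$ says nothing about planes that are not periodic. Nor is it enough to lie in a hyperbolic group, since horospheres give coarse copies of $\Z^2$ in the fundamental groups of closed hyperbolic $3$-manifolds. The proposal to replace subgroups by geometric copies, in this and in other problems, goes back to Whyte \cite[\S6]{Whyte}. We consider the following form of the problem: \emph{must a non-hyperbolic group with a finite classifying space contain a coarsely embedded Baumslag--Solitar group?} Some finiteness assumption is needed, because of the lamplighter group \cite{Jiang}. We know of no earlier counterexample, even among finitely presented groups.

We show that the answer is negative, already in dimension two. Our groups fail to be hyperbolic because they contain large pieces of a fractal plane. The volume growth of this plane is too fast for $\Z^2$, and too slow to produce the exponential Dehn function of $\BS(1,2)$.

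\subsection{Definitions, statements, and plan of the proof}
Finitely generated groups carry word metrics. A map $f$ between metric spaces is a \emph{coarse embedding} if for every $K$ there is $K'$ such that
$$d(x,y)\le K\Rightarrow d(f(x),f(y))\le K',\qquad d(f(x),f(y))\le K\Rightarrow d(x,y)\le K'.$$
Inclusions of finitely generated subgroups and quasi-isometric embeddings are examples. Given a finite presentation of a group $H$, we write $\Area(\gamma)$ for the least number of $2$-cells in a van Kampen diagram for a loop $\gamma$. The \emph{Dehn function} $\delta_H(\ell)$ is the largest area of a loop of length at most $\ell$. The group is hyperbolic exactly when $\delta_H$ has a linear upper bound.

Our main result is the following.

\begin{theorem}\label{main}
For every $d>2$ there is a group $G$ with a finite aspherical presentation such that
\begin{enumerate}
\item $G$ is not hyperbolic,
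\item if a finitely presented non-hyperbolic group $H$ coarsely embeds in $G$, then, for every $\eps>0$,
$$\ell^{d}\le\delta_H(\ell)\le e^{\eps\ell}\qquad\text{for all sufficiently large }\ell,$$
\item no Baumslag--Solitar group coarsely embeds in $G$.
\end{enumerate}
\end{theorem}

In particular, $G$ contains no quasi-flat, and no group quasi-isometric to $G$ has a Baumslag--Solitar subgroup. By (2), every CAT(0) group and every automatic group that coarsely embeds in $G$ is hyperbolic. One could try to repair the characterization by adding $G$ to the list of obstructions. The next result shows that no finite addition suffices.

\begin{theorem}\label{many}
There is an infinite sequence of groups with finite aspherical presentations, each satisfying (1) and (3), such that every finitely presented group that coarsely embeds in two of them is hyperbolic.

Consequently, given finitely many finitely presented non-hyperbolic groups, there is a non-hyperbolic group with a finite aspherical presentation into which none of them, and no Baumslag--Solitar group, coarsely embeds.
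\end{theorem}

Let us say what is not proved here. Whyte's own formulation asks for a \emph{translation-like action} of a Baumslag--Solitar group on a non-hyperbolic $2$-dimensional group, i.e., a free action by maps at bounded distance from the identity; see \cite{Cohen} and \cite[Question 1]{MP}. The orbit maps of such an action are injective and Lipschitz, but they need not be coarse embeddings. Theorem \ref{main} excludes the actions that have a coarsely embedded orbit, as the actions of subgroups and the horospherical actions of \cite{Cohen} do. It does not decide the question for arbitrary translation-like actions.

The relators of $G$ are rectangles, which we call bricks. The proof has two parts.
\begin{description}
\item[Diagrams] If a brick is determined by the labels at any one of its corners, then the Gauss--Bonnet formula shows that a reduced diagram of large area and short boundary looks, almost everywhere, like a tiling of the plane by bricks, cf.~Proposition \ref{regular}. Hence these tilings control the fillings of every group that coarsely embeds in $G$.
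\item[Self-similarity] We design the bricks so that every such tiling, even one that uses reflected bricks, comes from another one by a subdivision rule, cf.~Proposition \ref{desub}. The rule multiplies lengths by at most $2h$ and areas by about $2^h$, where $h$ is a parameter.
\end{description}
The difficulty in the second part is that finitely many bricks must be able to describe a brick of the next level as well as their own position in it. We solve it by letting each piece of a subdivided brick forget a small part of the description, with neighboring pieces forgetting different parts.

Several ingredients have a history. Local rules that force a substitution are due to Mozes \cite{Mozes} and Goodman-Strauss \cite{GS}, and, for combinatorial substitutions, to Fernique and Ollinger \cite{FO}. Tile sets that simulate themselves are studied in \cite{DRS}. Kari and Papasoglu \cite{KaP} constructed aperiodic square tiles that are determined by each corner, and related them to non-positively curved complexes. Our subdivision rule is one in the sense of \cite{CFP}, and our types are a variant of the collared tiles of \cite{AP}. The comparison of fillings in Lemma \ref{transport} is in the spirit of Gersten \cite{Gersten96} and of Kropholler and Pengitore \cite{KrP}. What we need, and what these works do not provide, is a tile set that is determined by corners, has a non-Euclidean subdivision rule, and stays rigid when reflections are allowed.

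\setcounter{tocdepth}{2}
\tableofcontents

\section{Preliminaries}

\subsection{Brick presentations}
A \emph{tile} of \emph{shape} $(s,t)$, with $1\le s,t\le3$, is a rectangle whose bottom is divided into $s$ edges and whose top is divided into $t$ edges. Its edges are called \emph{sides}. Their \emph{names} are $L$ and $R$ for the left and right ones, and $B_1,\dots,B_s$ and $T_1,\dots,T_t$ for those on the bottom and on the top. Horizontal sides are oriented to the right and vertical sides upward. Only the four vertices of the rectangle are called \emph{corners}.

\begin{definition}
A \emph{brick presentation} is a finite presentation whose generators are divided into horizontal and vertical ones, and whose relators are read around tiles with each side labelled by a generator of the corresponding kind. The labelled tiles are the \emph{bricks}. The presentation is \emph{deterministic} if, for each of the four corners, a brick is determined by the labels of its two sides at that corner.
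\end{definition}

In this section we fix a deterministic brick presentation. We denote by $G$ the group, by $X$ the presentation complex, and by $Y$ its universal cover, whose vertex set is $G$.

\begin{lemma}\label{tree}
The complex $Y$ is contractible, and the horizontal generators freely generate a subgroup $F$ of $G$. There is a map from $Y$ to a tree $\T$ that sends each $2$-cell onto an edge, and its bottom and top to the two endpoints. Distinct $2$-cells with a common horizontal edge are sent to distinct edges.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph whose vertices are the vertical generators and which has, for each brick, an edge from its left label to its right label. The bottom words and the top words define two maps from $\Gamma$ to the rose on the horizontal generators. The words are positive and the presentation is deterministic, so both maps are immersions. The complex $X$ is obtained by attaching $\Gamma\times[0,1]$ to the rose along these maps. Thus $X$ is a graph of graphs with $\pi_1$-injective attaching maps, and we take for $\T$ its Bass--Serre tree \cite{SW}. The last assertion holds because the universal cover of a component of $\Gamma$ embeds in the universal cover of the rose.
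\end{proof}

In particular, the boundary of each $2$-cell of $Y$ is embedded. By a \emph{diagram} we mean a van Kampen diagram $D$ together with a lift $D\to Y$. We write $|D|$ for its number of $2$-cells and $|\partial D|$ for its boundary length. Two $2$-cells are \emph{adjacent} if they share an edge, and they \emph{touch} if they share a vertex. Distances between $2$-cells are measured by adjacency.

Two adjacent $2$-cells form a \emph{mirror pair} if they carry the same brick and a common edge is the same side of both. Equivalently, they have the same image in $Y$. A complex mapping to $X$ is \emph{reduced} if it has no mirror pair. By van Kampen's lemma, a loop that is null-homotopic in a subcomplex $Z\subset Y$ bounds a reduced diagram with image in $Z$; see \cite[\S2]{MW}.

\subsection{Existence of planar pieces}
A \emph{wall} is a decomposition of $\R^2$ into tiles that is obtained by cutting each strip $\R\times[i,i+1]$, $i\in\Z$, along vertical edges and dividing each line $\R\times\{i\}$ into horizontal edges. The strips are its \emph{rows}. A \emph{plane} is a wall with a reduced combinatorial map to $X$ that takes horizontal edges to horizontal edges and vertical edges to vertical edges. In a plane, bricks may appear reflected in either direction.

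Give a tile the angle $\pi/2$ at its corners and the angle $\pi$ at its other vertices. A vertex of a diagram is \emph{special} if it lies on the boundary or its total angle is not $2\pi$.

\begin{lemma}\label{GB}
In a reduced diagram $D$, at most $6|\partial D|$ of the $2$-cells have a special vertex.
\end{lemma}

\begin{proof}
At an interior vertex the right angles come in pairs, one pair for each vertical edge. Thus the total angle is a multiple of $\pi$. It is not $\pi$. Indeed, a single straight angle is impossible because boundaries of cells embed, and two right angles would belong to a mirror pair by determinism. So an interior special vertex has angle $\theta\ge3\pi$, and its curvature is $2\pi-\theta\le-\theta/3$.

We may assume that $D$ is not a point. A boundary vertex of angle $\theta$ has curvature at most $\pi-\theta$, and the $2$-cells have curvature zero. The total curvature is $2\pi$ by the combinatorial Gauss--Bonnet formula \cite[\S4]{MW}. Hence the angles at special vertices add up to at most $3\pi|\partial D|$. Each of them is at least $\pi/2$.
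\end{proof}

Call a $2$-cell $c$ of a diagram \emph{$r$-regular} if the following two conditions hold. No cell within distance $r$ of $c$ has a special vertex. The union of these cells is the image of a ball of radius $r$ in some plane, under a combinatorial map over $X$ that takes the center to $c$.

\begin{proposition}\label{regular}
For each $r$ there is $C_r$ such that, in every reduced diagram $D$, all but at most $C_r|\partial D|$ of the $2$-cells are $r$-regular.
\end{proposition}

\begin{proof}
We claim that there is $r'$ such that $c$ is $r$-regular whenever no cell within distance $r'$ of $c$ has a special vertex. Since a cell is adjacent to at most eight others, the claim and Lemma \ref{GB} give the result with $C_r=6\cdot9^{r'}$.

If the claim fails, take counterexamples with $r'\to\infty$. A non-special vertex lies in at most four cells. So, along a subsequence, the labelled balls of each fixed radius stabilize. The limit is a connected surface $\Sigma$ without boundary, with a reduced map to $X$ and with all angles $2\pi$. It suffices to show that the universal cover $\widetilde\Sigma$ is a plane, because then the counterexamples are eventually $r$-regular.

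Each vertex of $\widetilde\Sigma$ lies on exactly two horizontal edges. So these edges form a $1$-manifold, which cuts $\widetilde\Sigma$ into strips and annuli. If one piece were an annulus, then so would be its neighbors, and hence all the pieces. This contradicts simple connectivity. So the pieces are strips, and by simple connectivity again they form a bi-infinite chain.
\end{proof}

\subsection{Upper bounds for the area}

\begin{proposition}\label{area}
Suppose that there is a polynomial $V$ such that every ball of radius $r$ in every plane has at most $V(r)$ tiles. Then for each $\eps>0$ there is $C$ such that $|D|\le Ce^{\eps|\partial D|}$ for every reduced diagram $D$.
\end{proposition}

\begin{proof}
Put $\ell=|\partial D|$, and let $o\in\T$ be the image of a boundary vertex. A cell of $D$ maps onto an edge of $\T$. Its \emph{depth} is the distance from $o$ to the farther endpoint of this edge, and its \emph{outer sides} are those that map to that endpoint. By Lemma \ref{tree}, an outer side of a cell of depth $i$ either lies in $\partial D$ or is shared with a cell of depth $i+1$. Crossing outer sides repeatedly, we must reach $\partial D$. So all depths are at most $\ell$.

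Fix $r\ge1$, and let $n_i$ be the number of cells of depth $i$. Starting from a $2r$-regular cell of depth $i$, we can cross $r$ outer sides and arrive at a cell of depth $i+r$. Two starting cells with the same arrival are at distance at most $2r$. So, assuming as we may that $V(2r)\ge2$, we have
$$n_i\le V(2r)\,n_{i+r}+C_{2r}\ell,\qquad\text{and hence}\qquad |D|\le 2C_{2r}\,\ell^2\,V(2r)^{\ell/r}.$$
It remains to choose $r$ with $V(2r)^{1/r}<e^\eps$.
\end{proof}

\subsection{Diagrams and coarse embeddings}\label{pushing}
We use two standard facts about a finitely presented group. First, suppose that the vertices of a diagram $E$, over some fixed finite presentation, are mapped to the group so that the ends of each edge go to points at bounded distance. Then the image of $\partial E$, completed to a loop by geodesics, has area $O(|E|)$. Second, if two loops of length at most $\ell$ fellow travel at bounded distance, then their areas differ by $O(\ell)$. In both cases one only has to fill loops of bounded length.

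\begin{lemma}\label{transport}
Let $H$ be a group with a finite presentation, let $A\subset H$, and let $f:A\to G$ be a coarse embedding. There is $K$ with the following property. If $E$ is a diagram for $H$ whose vertices map onto a subset $E^0$ of $A$, then there is a reduced diagram $D$ for $G$, with all its vertices within distance $K$ of $f(E^0)$, such that
$$|\partial D|\le K|\partial E|\qquad\text{and}\qquad\Area(\partial E)\le K\bigl(|D|+|\partial E|\bigr).$$
\end{lemma}

\begin{proof}
Extend $f$ over the edges of $E$ by geodesics, and over its $2$-cells by diagrams of bounded diameter. The image $\gamma$ of $\partial E$ has length $O(|\partial E|)$. It is null-homotopic in the subcomplex spanned by the vertices within a uniform distance $K_0$ of $f(E^0)$. Let $D$ be a reduced diagram for $\gamma$ in this subcomplex.

For each vertex $y$ of $D$ choose $g(y)\in E^0$ with $d(f(g(y)),y)\le K_0$. Since $f$ is a coarse embedding, $g$ takes the ends of each edge to points at bounded distance, and $g(\gamma)$ fellow travels $\partial E$. The two facts above give the last inequality.
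\end{proof}

\section{The self-similar bricks}
Fix an integer $h\ge4$. We first describe a subdivision rule. Then we define a finite set of wirings, which say what information crosses each side of a tile, and a finite set of types. Only after that do we define the bricks. A brick will store a tuple of types, but neither a wiring nor a type involves any stored value, so the construction is not circular.

\subsection{The subdivision rule}
We subdivide a tile of shape $(s,t)$ into a \emph{template} with $2h$ rows. The rows of the lower half are numbered $1,\dots,h$ from the bottom, and are as follows; see Figure \ref{fig}.

Cut each bottom side into three edges. Row $1$ has one tile over each middle third. It also has one tile at each of the $s+1$ vertices of the bottom, lying over the one or two thirds at that vertex. So it has $2s+1$ tiles.

Row $i+1$ consists of \emph{bridges} and \emph{plain tiles}. There is one bridge over each point where two tiles of row $i$ meet, and it has one bottom side on each of these two tiles. A plain tile has a single bottom side, lying on a tile of row $i$. There is at most one plain tile on each tile of row $i$. There is exactly one on the first and on the last tile, and these two are the ends of row $i+1$. Thus every tile of row $i$ has two or three top sides.

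If row $i$ has $k$ tiles, row $i+1$ can have any number of tiles from $k+1$ to $2k-1$. We fix choices for which rows $1,2,3$ have $(3,5,9)$, $(5,7,9)$, or $(7,8,9)$ tiles, according as $s=1$, $2$, or $3$. From then on we put a plain tile on every tile. So row $h$ has $2^h+1$ tiles, alternately plain tiles and bridges.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1.1,yscale=0.7]
\foreach \a/\b in {2/4,5/7} \fill[gray!30] (\a,1) rectangle (\b,2);
\foreach \a/\b in {1.5/2.5,3.6/4.3,4.7/5.4,6.5/7.5} \fill[gray!30] (\a,2) rectangle (\b,3);
\foreach \y in {0,1,2,3} \draw (0,\y)--(9,\y);
\foreach \x in {0,3,6,9} \draw (\x,0)--(\x,1);
\foreach \x in {0,2,4,5,7,9} \draw (\x,1)--(\x,2);
\foreach \x in {0,1.5,2.5,3.6,4.3,4.7,5.4,6.5,7.5,9} \draw (\x,2)--(\x,3);
\end{tikzpicture}
\caption{Rows $1$, $2$, and $3$ for $s=1$. The bridges are shaded.}\label{fig}
\end{figure}

The upper half is the mirror image of this construction with $t$ in place of $s$. Its rows are numbered $1,\dots,h$ from the top. We glue the two halves tile to tile along the \emph{middle line}, on which each tile of a row $h$ has one side. Two plain tiles glued in this way are \emph{twins}.

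The tiles of the template are the \emph{children} of the original tile, and their positions in the template are their \emph{places}. A \emph{vertex child} is one that contains a vertex of the parent. A \emph{side child} is any other child that meets the boundary. The remaining ones are \emph{inner}. The \emph{carrier} of a child is, respectively, that vertex, the side that it meets, or the parent itself. Since every horizontal edge is cut into $3$ parts and every vertical edge into $2h$, a wall $W$ has a subdivision $\si W$, which is again a wall. The following properties are read off from the construction.
\begin{enumerate}
\item[(S1)] A tile has at least $2^h$ and at most $2^{h+3}$ children.
\item[(S2)] The children that are not inner form a ring along the boundary. Each meets the boundary in an arc, and only consecutive ones touch. Two consecutive ones are a vertex child and a side child, or two side children with the same vertical carrier.
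\item[(S3)] Every tile of $\si W$ that touches a tile $c$ is a child of a tile that contains the carrier of $c$.
\end{enumerate}

\subsection{Wirings}
Put $N=2^{h+4}$. We call the elements of $\{1,\dots,N\}$ \emph{registers}.

\begin{definition}
A \emph{wiring} consists of a shape, of a list $\lambda_k$ of at least six distinct registers for each side $k$, and possibly of a \emph{gate}, which is one of the eight side names. We require that
\begin{enumerate}
\item[(W1)] register $1$ occurs in a list only in the first or second position, if at all,
\item[(W2)] at each corner, every register occurs in one of the two lists, except possibly register $2$ when there is a gate.
\end{enumerate}
\end{definition}

There are finitely many wirings. An example is given by $\lambda_k=(1,\dots,N)$ for all $k$.

Given a wiring of a tile, we wire its children. Take formal variables $u$, $v_k$ (one for each side $k$), and $x_1,\dots,x_N$, ordered as listed. We identify the registers of the parent with $x_1,\dots,x_N$. Each child \emph{holds} exactly $N$ variables. These, in order, are its registers.
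\begin{itemize}
\item A vertex child holds $x_1,\dots,x_N$, and it \emph{hides} $u$. It has the gate of the parent, if there is one.
\item A side child with carrier $k$ in row $i$ hides the third and fourth entries of $\lambda_k$ if $i$ is odd, and the fifth and sixth if $i$ is even. It holds $u$, $v_k$, and the remaining $x_j$. By (W1), its first three registers are $u,v_k,x_1$. Its gate is $k$.
\item An inner child hides one $x_j$, and it holds $u$ and the remaining $x_j$. It has no gate. The hidden variable is neither $x_1$ nor one hidden by a side child. Twins hide the same variable, and otherwise distinct inner children hide distinct variables.
\end{itemize}
The choices in the last item are possible by (S1), and we fix them for each wiring of the parent. Note that twins hold the same variables also when they are side children.

The lists are as follows.
\begin{itemize}
\item An edge between two children lists, in order, the variables that both hold.
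\item The first and the last part of a side $k$ of the parent have the list $\lambda_k$.
\item Any other part of $k$ belongs to a side child. Its list begins with $u,v_k$ if $k$ is the right side or a top side, and with $v_k,u$ otherwise. It continues with $\lambda_k$, from which the two hidden entries are removed.
\end{itemize}
From (S2) and the choices above we obtain the basic property of the construction:
\begin{equation}\label{disjoint}
\text{two children that touch and are not twins hide disjoint sets.}
\end{equation}

\begin{lemma}
These rules give each child a wiring.
\end{lemma}

\begin{proof}
The lists have at least six entries, and (W1) is immediate. To check (W2), consider a corner of a child $c$.

If both sides at the corner are interior to the template, then the two children across them touch and are not twins. By \eqref{disjoint}, each variable held by $c$ is held by one of them, except possibly $v_k$. In that case $v_k$ is register $2$ of $c$, and $c$ has a gate.

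Suppose that exactly one of the two sides lies on the boundary, in the side $k$ of the parent. The child $c'$ across the other one is next to $c$ in the ring. If $c$ is a vertex child, then $c'$ hides only entries of $\lambda_k$, and the boundary side lists these. If $c$ is a side child, then $c'$ hides only $u$ or entries of $\lambda_k$. The boundary side lists $u$, $v_k$, and all the entries of $\lambda_k$ that $c$ holds.

If both sides lie on the boundary, then $c$ has the registers, the two lists, and the gate of the parent.
\end{proof}

\subsection{Types}
A \emph{wired wall} is a wall in which each tile has a wiring of its shape. No relation between the wirings of adjacent tiles is required. If $W$ is wired, then so is $\si W$.

Let $z$ be a vertex, an edge, or a tile of $W$. The \emph{star} of $z$ records, for each tile that contains $z$, the wiring of that tile and the position of $z$ in it. The \emph{type} of a tile of $\si W$ consists of the wiring of its parent, its place, and the star of its carrier. Let $\Theta$ be the set of all types that occur, over all wired walls $W$. It is finite and non-empty.

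\begin{lemma}\label{types}
Let $c$ be a tile of $\si W$, of type $\tau$.
\begin{enumerate}
\item The type $\tau$ determines the stars in $\si W$ of $c$, of its sides, and of its vertices. So it determines the type $\tau\cdot p$ of the child of $c$ at any place $p$. It also determines the name $\bar k$ that a side $k$ of $c$ has in the adjacent tile.
\item If $c$ is a vertex child, then $\tau$ determines the type of the tile across each side of $c$.
\item The type $\tau$ and a place $p$ determine the type of the tile of $\si^2W$ across each side of the child of $c$ at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The star of the carrier tells how the tiles that contain it are arranged around it, and how they are wired. So (1) follows from (S3).

A tile adjacent to a given child either has the same parent, or lies across a side of the parent and has the same carrier. In the second case its type is read off from the star of that carrier. In the first case we need only the star of its own carrier. In (2), this carrier contains the vertex that carries $c$, so its star is read off from the star of that vertex. In (3), this carrier is a cell of $c$, so its star is given by (1).
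\end{proof}

We speak of the shape, the lists, and the gate of a type $\tau$, meaning those of a tile of type $\tau$. Call a pair $(\tau,\xi)\in\Theta^2$ \emph{compatible} if $\tau$ is the type of a vertex child, or if $\tau=\xi\cdot p$ for some place $p$. For a compatible pair and a side $k$ of $\tau$, let $\nu_k(\tau,\xi)$ be the type of the tile across $k$, as given by Lemma \ref{types}(2) or (3). In all other cases $\nu_k(\tau,\xi)$ is undefined. By construction,
\begin{equation}\label{realized}
\tau\text{ and }\nu_k(\tau,\xi)\text{ are the types of two tiles of some }\si W\text{, adjacent along }k.
\end{equation}

\subsection{The presentation}

\begin{definition}
A \emph{brick} is a pair $b=(\tau,x)\in\Theta\times\Theta^N$ such that $(\tau,x_1)$ is compatible and such that, if $\tau$ has the gate $k$, then $\nu_k(x_1,x_3)$ is defined and equal to $x_2$. It has the shape of $\tau$. The label of its side $k$ is
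$$\Bigl(\ \bigl\{(\tau,k),\ (\nu_k(\tau,x_1),\bar k)\bigr\},\ \ (x_j)_{j\in\lambda_k}\ \Bigr).$$
We call the two parts of a label its \emph{tag} and its \emph{message}. We denote by $G_h$ the group whose generators are these labels and whose relators are these bricks.
\end{definition}

Bricks exist: take $(\xi\cdot p,(\xi,\dots,\xi))$ with $p$ an inner place.

Suppose that the side $k$ of $(\tau,x)$ and the side $k'$ of $(\tau',x')$ have the same label. The tag leaves two possibilities. Either $(\tau',k')=(\tau,k)$, and we say that the bricks are \emph{folded} along these sides, or $(\tau',k')=(\nu_k(\tau,x_1),\bar k)$, and we say that they are \emph{matched}. The second case occurs exactly when one side is a top and the other a bottom, or one is a right and the other a left side.

\begin{lemma}\label{determined}
The presentation of $G_h$ is deterministic. Moreover, calling a side of a brick interior if it is interior to the template recorded in its type, we have the following.
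\begin{enumerate}
\item A brick is determined by the labels of two consecutive interior sides on its top, or on its bottom.
\item A twin is determined by the label of its side on the middle line.
\item Two twins matched along the middle line are determined by the labels of their two left sides, if these are interior, and likewise for the right sides.
\end{enumerate}
\end{lemma}

\begin{proof}
The tag of any one side gives the type. At a corner, the two messages give all the registers by (W2), except possibly the second, which is then given by the gate. In (1), the two children across the sides touch and are not twins, so we conclude in the same way by \eqref{disjoint}. In (2), the message contains all the registers. In (3), the twins therefore have the same values in their registers. The children across the two sides are bridges glued to each other, so \eqref{disjoint} applies again.
\end{proof}

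Given a brick $b=(\tau,x)$, give the formal variables the values
$$u=\tau,\qquad v_k=\nu_k(\tau,x_1),\qquad x_1,\dots,x_N.$$
At each place $p$ of the template, put the type $\tau\cdot p$ and the values of the variables held there. Call the result $\si(b)$.

\begin{lemma}\label{substitution}
Let $b$ and $b'$ be bricks.
\begin{enumerate}
\item The tiles of $\si(b)$ are bricks, matched along all interior edges.
\item If $b$ and $b'$ are matched along a side, then $\si(b)$ and $\si(b')$ are matched along all its parts.
\item The label of a side of $b$ can be recovered from the labels of its parts in $\si(b)$, by a rule that does not depend on $b$ or on the side.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every child other than a vertex child has $\tau$ in its first register, so compatibility holds. The gate of a side child requires $v_k=\nu_k(u,x_1)$, which is true. The gate of a vertex child is that of $b$. Adjacent children have the same tag by the definition of $\nu$, and they list the same variables.

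(2) Let $\tau$ and $\tau'$ be the types of $b$ and $b'$. By \eqref{realized}, they occur on adjacent tiles of some $\si W$. Their children are then adjacent in $\si^2W$, so the tags agree. On the first and the last part of the side, both messages are the common message of $b$ and $b'$. On any other part, both messages begin with $\tau$ and $\tau'$, the type of the left or lower brick coming first. Both continue with the common message, with the same two positions removed.

(3) The message is that of the first part. The two types in the tag are the first two entries in the message of the second part. The two side names appear in the star of the carrier, which is recorded in both types of the tag of the second part.
\end{proof}

By (1) and (2) we can iterate $\si$. We call the rectangle $\si^j(b)$ a \emph{supertile of level $j$}.

\subsection{Every plane is a subdivision}

\begin{proposition}\label{desub}
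Every plane $\Pi$ is obtained from a plane $\Pi'$ by replacing each brick $b$ with $\si(b)$, reflected as $b$ is.
\end{proposition}

\begin{proof}
Each tile of $\Pi$ has a type, and hence a place in a wired template. By \eqref{realized}, a tile matched with it along an interior side has the adjacent place in the same wired template. Two tiles with a common vertical edge, whether matched or folded, have their places in the same half and in the same row. So each row of $\Pi$ belongs to a half and has a number in $\{1,\dots,h\}$. All the vertical edges of a row point the same way. Hence, along a horizontal line of $\Pi$, either all the edges are matched or all are folded. We say that the line is \emph{interior} if its edges are interior sides.

\emph{Step 1: all interior lines are matched.} We make two observations.

(a) An interior line is matched if some tile has two sides on it, or if it is a middle line and borders a twin. Indeed, suppose that it is folded. The tile across the first of these sides has the same type, so it has the same sides on the line. By Lemma \ref{determined}(1) or (2), the two tiles form a mirror pair.

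(b) If a matched line separates rows numbered $i$ and $i+1$, then these two rows are a concatenation of complete copies, possibly reflected, of rows $i$ and $i+1$ of templates. Indeed, each vertex on the corresponding line of a template, other than its two ends, is a non-corner vertex of one of the tiles. This tile forces the next edge of the line, and with it the places on both sides. So from any edge we can follow the template to both ends.

Now consider a row numbered $i<h$. Each of its tiles has at least two sides toward row $i+1$. By (a) that line is matched, and by (b) the row consists of complete rows of templates. If $i>1$, the row therefore contains bridges, and its other line is matched too.

Consider a row numbered $h$. Suppose that it has no bridge, so that it consists of twins. Its middle line is matched by (a). Take a tile $c$ of the row and an interior vertical side $e$ of $c$. The tile $c'$ across $e$ is not a bridge, so $c$ and $c'$ are folded along $e$. Their twins are then folded along the vertical edge that continues $e$. By Lemma \ref{determined}(3), $c$ and $c'$ form a mirror pair, which is impossible. So the row has a bridge. By (a) and (b), its line toward row $h-1$ is matched and it consists of complete rows of templates. Thus it contains twins, and its middle line is matched.

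\emph{Step 2: the blocks form a wall.} By Step 1 and (b), and since the halves are glued tile to tile, $\Pi$ is partitioned into copies of templates, which we call \emph{blocks}. The blocks are arranged in strips of $2h$ rows. Consecutive blocks of a strip share a whole vertical side. On a line between two strips, an edge is a middle third for the block on one side if and only if it is one for the block on the other side. This is clear if the edge is folded, and follows from \eqref{realized} if it is matched. So both strips group the edges of the line into the same triples. Hence the blocks are the tiles of a wall $\Pi'$.

\emph{Step 3: each block is of the form $\si(b)$.} Fix a block and one of the variables $u,x_1,\dots,x_N$. By \eqref{disjoint}, the children that hide it form pairwise disjoint closed discs, each of which is a child or a pair of twins. Each disc meets the boundary of the block in an arc or not at all. So any two children that hold the variable are joined by a chain of adjacent children that hold it. The messages along the chain show that it has the same value in all of them.

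Let $\tau$ be the value of $u$, and let $x$ be the tuple of the other values. A child at a place $p$ that holds $u$ has a type compatible with $\tau$, so this type is $\tau\cdot p$. Each vertex child is matched with such a child, so its type is also the one prescribed by $\tau$. The gate of a side child with carrier $k$ shows that $\nu_k(\tau,x_1)$ is defined and is the value of $v_k$. In particular, $(\tau,x_1)$ is compatible. If $\tau$ has a gate, then the vertex children have the same gate and hold $x$. Thus $b=(\tau,x)$ is a brick, and the block is $\si(b)$.

By Lemma \ref{substitution}(3), two blocks give the same label to a common edge of $\Pi'$. So $\Pi'$ maps to $X$. A mirror pair in $\Pi'$ would give one in $\Pi$. Hence $\Pi'$ is a plane.
\end{proof}

\section{Consequences of self-similarity}

\subsection{Growth of planes and supertiles}

\begin{corollary}\label{growth}
Every tile of a plane lies in a supertile of each level. In a plane or in a supertile, at most $25(2r)^{h+3}$ tiles can be reached from a given one in at most $r$ steps, $r\ge1$, each step going to a touching tile.
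\end{corollary}

\begin{proof}
For the first assertion, iterate Proposition \ref{desub}. By (S3), two tiles that touch a common tile have parents that touch or coincide. So tiles that are at most $2^j$ steps apart have $j$-th ancestors that touch or coincide. A tile touches at most $24$ others, and by (S1) it has at most $2^{(h+3)j}$ descendants after $j$ subdivisions. Choose $j$ with $r\le2^j\le2r$. For a supertile of level less than $j$, the bound follows from (S1) alone.
\end{proof}

From now on, a supertile comes with a lift to $Y$, so that it is a diagram for $G_h$.

\begin{lemma}\label{supertiles}
Let $S$ be a supertile of level $j$.
\begin{enumerate}
\item We have $\Area(\partial S)=|S|\ge2^{hj}$ and $|\partial S|\le8(2h)^j$. The $1$-skeleton of $S$ has diameter at most $9(2h)^j$.
\item The vertices of $S$ are distinct elements of $G_h$, and there are at least $2^{hj}$ of them.
\item For each $K$ there is $K'$, independent of $S$ and $j$, such that two vertices of $S$ at distance at most $K$ in $G_h$ are at distance at most $K'$ in the $1$-skeleton of $S$.
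\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $Y$ is contractible and $2$-dimensional, $\partial S$ bounds a unique $2$-chain. No brick of $S$ is reflected, so the coefficients of this chain all have the same sign. Hence every diagram for $\partial S$ has at least $|S|$ cells, and $|S|\ge2^{hj}$ by (S1). There are $(2h)^j$ rows, and the top and the bottom have length at most $3^{j+1}$. Starting from any vertex, a row can be crossed by a path of length at most $3$. The remaining bounds follow.

(2) and (3) There is a homomorphism $G_h\to\Z$ that sends the vertical generators to $1$ and the horizontal ones to $0$. So if $d(y,z)\le K$ in $G_h$, the horizontal lines of $S$ through $y$ and $z$ are at most $K$ rows apart. Join $z$, by a path in $S$ of length at most $3K$, to a vertex $z'$ on the line of $y$. The word read along this line from $y$ to $z'$ is positive or negative. By Lemma \ref{tree}, it is the reduced word of $y^{-1}z'$ in the free group $F$. This element has length at most $4K$ in $G_h$, so there are finitely many possibilities for the word. This proves (3). The case $K=0$ gives the first part of (2). Finally, distinct tiles have distinct lower left corners.
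\end{proof}

\subsection{Existence of supertiles near a coarse subgroup}

\begin{proposition}\label{capture}
Let $H$, $A$, $f:A\to G_h$, and $K$ be as in Lemma \ref{transport}. Let $E_1,E_2,\dots$ be diagrams for $H$ with $E_m^0\subset A$ and
$$\Area(\partial E_m)/|\partial E_m|\to\infty.$$
Then for each $j$ there are an index $m$ and a supertile of level $j$ whose vertices are all within distance $K$ of $f(E_m^0)$.
\end{proposition}

\begin{proof}
Let $D_m$ be the reduced diagram that Lemma \ref{transport} associates with $E_m$. Then $|D_m|/|\partial E_m|\to\infty$, while $|\partial D_m|\le K|\partial E_m|$. Put $r=2^{(h+3)j}$. By Proposition \ref{regular}, some $D_m$ has an $r$-regular cell. So a ball of radius $r$ in some plane maps to $D_m$ over $X$. By Corollary \ref{growth} and (S1), this ball contains a supertile of level $j$. Composing with $D_m\to Y$ gives the required lift.
\end{proof}

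If $H$ is finitely presented and not hyperbolic, then such diagrams $E_m$ exist with $A=H$.

\subsection{Bounds for the Dehn function}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $h\ge4$ with $\alpha:=h/\log_2(2h)>d$, and let $G=G_h$. Its presentation is finite, and it is aspherical by Lemmas \ref{determined} and \ref{tree}. By Lemma \ref{supertiles}(1), it satisfies no linear isoperimetric inequality. This proves (1).

Let $H$ be finitely presented and not hyperbolic, and let $f:H\to G$ be a coarse embedding. By Corollary \ref{growth}, Proposition \ref{area} applies to $G$. Together with Lemma \ref{transport}, it gives the upper bound in (2).

For the lower bound, Proposition \ref{capture} gives a supertile $S$ of each level $j$ within a fixed distance $K$ of $f(H)$. For each vertex $y$ of $\partial S$ choose $g(y)\in H$ with $d(f(g(y)),y)\le K$. This gives a loop in $H$ of length at most $C(2h)^j$. Here and below, $C$ denotes a constant that does not depend on $j$. Fill this loop in $H$ and apply $f$. The image of the loop fellow travels $\partial S$. So the two facts in \S\ref{pushing} give
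$$2^{hj}\le\Area(\partial S)\le C\,\delta_H\bigl(C(2h)^j\bigr)+C(2h)^j.$$
Since $2^{hj}=(2h)^{\alpha j}$ and $\delta_H$ is non-decreasing, there is $c>0$ with $\delta_H(\ell)\ge c\,\ell^\alpha$ for all large $\ell$. This proves (2).

The group $\Z^2$ has quadratic Dehn function, and $\BS(1,n)$ with $n\ge2$ has exponential Dehn function \cite{Gersten92}. By (2), none of these coarsely embeds in $G$. To prove (3), we recall why every $\BS(m,n)$ contains one of them. If $|m|=1$, then $\langle a,b^2\rangle\cong\BS(1,n^2)$, and the case $|n|=1$ is symmetric. If $|m|,|n|\ge2$, then $a^n$ commutes with $bab^{-1}a$. The first element fixes a vertex of the Bass--Serre tree and the second translates along an axis, so they generate $\Z^2$.
\end{proof}

\subsection{No finite list of obstructions}

\begin{proposition}\label{pair}
Let $h,h'\ge4$ satisfy $2^{h'}>(2h')^{h+3}$. Then every finitely presented group that coarsely embeds in both $G_h$ and $G_{h'}$ is hyperbolic.
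\end{proposition}

\begin{proof}
Suppose that $H$ is a counterexample. By Proposition \ref{capture}, some bounded neighborhood $A$ of the image of $H$ in $G_h$ contains the vertices of a supertile $S_m$ of each level $m$. The set $A$ coarsely embeds in $H$, so there is a coarse embedding $f:A\to G_{h'}$.

By Lemma \ref{supertiles}(1), we can apply Proposition \ref{capture} to $f$ and the diagrams $S_m$, with $G_h$ as the source group. We obtain a constant $K$ and, for each $j$, a supertile $S'$ of level $j$ for $G_{h'}$ that lies within distance $K$ of some $f(S_m^0)$. For each vertex $y$ of $S'$, choose a vertex $g(y)$ of $S_m$ with $d(f(g(y)),y)\le K$.

By Lemma \ref{supertiles}(2), the fibers of $g$ have bounded size. The ends of an edge of $S'$ are sent to points at bounded distance in $G_h$, and hence in $S_m$ by Lemma \ref{supertiles}(3). These bounds do not depend on $j$. So the image of $g$ has diameter at most $C(2h')^j$ in the $1$-skeleton of $S_m$. Counting vertices with Corollary \ref{growth}, we get
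$$2^{h'j}\le C'(2h')^{(h+3)j}\qquad\text{for all }j,$$
with $C'$ independent of $j$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Choose $9\le h_1<h_2<\cdots$ with $2^{h_{i+1}}>(2h_{i+1})^{h_i+3}$. Since $h_i/\log_2(2h_i)>2$, the proof of Theorem \ref{main} shows that each $G_{h_i}$ satisfies (1) and (3). Proposition \ref{pair} applies to any two of these groups. So each member of a given finite family of finitely presented non-hyperbolic groups coarsely embeds in at most one $G_{h_i}$. Any of the remaining $G_{h_i}$ has the property claimed.
\end{proof}

\end{document}
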